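\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{weyltheorem}{Symplectic Theorem}
\newtheorem*{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\diam}{diam}
\newcommand\C{\mathbf C}
\newcommand\R{\mathbf R}
\newcommand\Z{\mathbf Z}
\newcommand\Q{\mathbf Q}
\newcommand\bY{\mathbf Y}
\newcommand\abs[1]{\left|#1\right|}
\newcommand\cyc{\langle\phi\rangle}

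\title{The automorphism group of an affine variety:\\ Acylindrical hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $X$ be an irreducible complex affine variety with coordinate ring $A$, and identify $\Aut(X)$ with the group of $\C$-algebra automorphisms of $A$. A \emph{flow} on $X$ is a nonzero locally nilpotent derivation $\delta$ of $A$, or equivalently a nontrivial algebraic action $s\mapsto\exp(s\delta)$ of the additive group. For each $r\in\ker\delta$ there is an automorphism $\exp(r\delta)$, which we call a \emph{twist about $\delta$}. The twists about all flows generate the \emph{special automorphism group} $\SAut(X)$, a normal subgroup of $\Aut(X)$. This group can be enormous. When $X$ is flexible of dimension $\ge2$ it is infinitely transitive on the smooth locus \cite{AFKKZ}; examples include affine spaces, semisimple groups, and nondegenerate toric varieties.

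A group is \emph{acylindrically hyperbolic} if it has a nonelementary acylindrical action on a Gromov hyperbolic space. By a theorem of Osin \cite{Osin}, it is enough that the group is not virtually cyclic and acts on a hyperbolic space with a loxodromic \emph{WPD element} $\phi$. The WPD condition says that for each point $x$ and each $R$ there is an $M$ such that only finitely many group elements move both $x$ and $\phi^Mx$ by at most $R$.

Handel and Mosher \cite{HM} proved that the free splitting complex is hyperbolic, carrying the work of Masur and Minsky \cite{MM} from mapping class groups to $\Out(F_n)$. Their method is to project onto paths made of elementary moves, and to prove that the projections are contracting. We take that method from the automorphisms of a free group to the automorphisms of an arbitrary affine domain, with flows in the role of free splittings and twists in the role of folds.

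\begin{maintheorem}
Let $X$ be an irreducible complex affine variety, and let $\alpha,\beta$ be flows on $X$ with different kernels. Then $\Aut(X)$ acts on a quasi-tree so that some product of twists about $\alpha$ and $\beta$ is a loxodromic WPD element. Every subgroup of $\Aut(X)$ that contains the twists about $\alpha$ and $\beta$ is acylindrically hyperbolic.

In particular, for every $X$ the group $\SAut(X)$ is either abelian or acylindrically hyperbolic.
\end{maintheorem}

There is no assumption on the dimension, singularities or birational type of $X$, and $\Aut(X)$ need not have a dense orbit. Among varieties that carry a flow the hypothesis is also necessary. If all flows have the same kernel then $\SAut(X)$ is an infinite abelian normal subgroup, which an acylindrically hyperbolic group cannot have \cite{Osin}.

A twist about a Hamiltonian flow is usually not symplectic, so the next result is not a special case of the Main Theorem. The two are proved together.

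\begin{weyltheorem}
For every $k\ge1$, the group $\Symp(\C^{2k})$ of polynomial symplectomorphisms and the automorphism group of the $k^{\text{th}}$ complex Weyl algebra are acylindrically hyperbolic.
\end{weyltheorem}

\begin{maincorollary}
Each acylindrically hyperbolic group $G$ in these two theorems has a proper, nonabelian, free normal subgroup, and every countable group embeds in a quotient of $G$. The space of homogeneous quasimorphisms of $G$ has infinite dimension. If $\SAut(X)$ is nonabelian then it is not simple, and there is no bound on the number of twists needed to express its elements.
\end{maincorollary}

For the plane these results are well known. Danilov \cite{Danilov} proved that $\SAut(\C^2)$ is not simple, and Minasyan and Osin \cite{MO} proved that $\Aut(\C^2)$ is acylindrically hyperbolic, in both cases using its splitting as an amalgam. Cantat and Lamy \cite{CL} proved that the plane Cremona group is not simple. In dimension three, acylindrical hyperbolicity was proved for the tame subgroup of $\Aut(\mathrm{SL}_2)$ by Martin \cite{Martin}, using the complex of Bisi, Furter and Lamy \cite{BFL}, and for the tame subgroup of $\Aut(\C^3)$ by Lamy and Przytycki \cite{LP}. These are the closest antecedents of the Main Theorem, which contains both of them over $\C$. Nonsimplicity of the unimodular automorphism group of $\C^n$, $n\ge3$, is also the subject of a preprint of Karzhemanov \cite{Karzhemanov}.

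The proofs in \cite{Martin,LP} rest on descriptions of the relations in the tame groups, which come from Shestakov--Umirbaev theory. By contrast, we use no information about generators or relations. The price is that our quasi-tree depends on choices: unlike \cite{HM,LP}, we do not prove hyperbolicity of a canonically defined complex.

\subsection*{Outline of the proof}

Apart from elementary properties of flows, the construction of the action uses two outside results: the quasi-trees of Bestvina, Bromberg and Fujiwara \cite{BBF}, and Iitaka's finiteness theorem for varieties of log general type \cite{Iitaka}.

\subparagraph{Section~\ref{SectionFlows}.} The degree $\deg_\delta f$ of a function along a flow serves as an intersection number. We bound it from below using leading forms, a technique that goes back to Makar-Limanov \cite{ML}; see also \cite{DHM}. We then show that a twist $\exp(r^M\delta)$ behaves like the $M^{\text{th}}$ power of a Dehn twist.

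\subparagraph{Section~\ref{SectionAxioms}.} We state four axioms for a pair of flows, and verify them under the hypothesis of the Main Theorem. This reduces the theorem to Proposition~\ref{PropWPD}, which produces a WPD element from the axioms. One axiom plays the part that Whitehead's lemma plays in Algom-Kfir's work on contracting axes in outer space \cite{AK}.

\subparagraph{Section~\ref{SectionPaths}.} Twisting alternately about two flows, as in Thurston's construction of pseudo-Anosov maps \cite{Thurston} and its $\Out(F_n)$ version \cite{CP}, gives a \emph{twist path}. We project every flow on $X$ to such a path and prove a contraction inequality. An inequality of Behrstock's type \cite{Behrstock} follows at once.

\subparagraph{Section~\ref{SectionAxis}.} We choose a periodic twist path in which a few widely spaced twists are much larger than the rest. A translate with a long projection to this path must match it at the large twists, and this leaves finitely many possibilities.

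\subparagraph{Section~\ref{SectionProof}.} We verify the projection axioms of \cite{BBF}, and deduce the two theorems and the corollary.

\section{Flows and twists}
\label{SectionFlows}

Throughout, $n=\dim X$, and all derivations are $\C$-linear.

\subsection{Degree functions and leading parts}

A \emph{degree function} on a commutative $\C$-domain $R$ is a function $v\colon R-\{0\}\to\Z_{\ge0}$, extended by $v(0)=-\infty$, such that
$$v(fg)=v(f)+v(g),\qquad v(f+g)\le\max\{v(f),v(g)\}.$$
The associated graded ring $\gr_vR$ is a domain. We write $\bar f\in\gr_vR$ for the \emph{leading form} of $f\ne0$. An automorphism $g$ acts on derivations and degree functions by $g\cdot\delta=g\delta g^{-1}$ and $g\cdot v=v\circ g^{-1}$.

We use the following standard facts without further comment. For the first two see \cite[Chapter~1]{Freudenburg}.
\begin{enumerate}
\item If $\delta$ is a locally nilpotent derivation of $R$, then $\deg_\delta f=\max\{j\mid\delta^jf\ne0\}$ is a degree function. Hence $\ker\delta$ is algebraically closed in $R$ and contains every divisor of each of its nonzero elements.
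\item If $\delta$ is a flow on $X$ then $\trdeg\ker\delta=n-1$. If $L$ is the fraction field of $\ker\delta$, then $A\subset L[y]$ for some $y\in A$, and $\delta$ is an $L$-multiple of $d/dy$.
\item At a smooth point of $X$, the differentials of a subset $S\subset A$ span a space of dimension at most $\trdeg\C[S]$, with equality on a dense open set.
\end{enumerate}
It follows that two flows with the same kernel commute, and that if one kernel contains another then they are equal. If two kernels differ, then their intersection has transcendence degree $\le n-2$, and their union generates an algebra of transcendence degree $n$.

A nonzero derivation $\delta$ is \emph{$v$-bounded} if the numbers $v(\delta f)-v(f)$, $f\ne0$, are bounded above. Their maximum $e$ is the \emph{$v$-degree} of $\delta$. The induced derivation $\bar\delta$ of $\gr_vA$ of degree $e$ is the \emph{leading part} of $\delta$. It is nonzero, and $\bar\delta^j\bar f$ is either zero or the leading form of $\delta^jf$. So if $\delta$ is a flow, then $\bar\delta$ is locally nilpotent and $\deg_{\bar\delta}\bar f\le\deg_\delta f$. Since $\deg_{\bar\delta}$ is a degree function, we obtain:

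\begin{lemma}\label{LemmaLeading}
Let $\delta$ be a $v$-bounded flow. If $\bar r^{\,k}$ divides $\bar f$ in $\gr_vA$ and $\bar\delta\bar r\ne0$, then $\deg_\delta f\ge k$. \qed
\end{lemma}

Given a finite sequence of flows $\mathbf w=(\xi_1,\ldots,\xi_l)$, consider the automorphism
$$\Phi_{\mathbf w}=\exp(s_l\xi_l)\circ\cdots\circ\exp(s_1\xi_1)$$
of $A[s_1,\ldots,s_l]$. For $f\in A$ let $\deg_{\mathbf w}f$ be the total degree of $\Phi_{\mathbf w}(f)$ in the variables $s_i$. This is a degree function on $A$.

\begin{lemma}\label{LemmaWords}
Every nonzero derivation of $A$ is $\deg_{\mathbf w}$-bounded, and there is a constant $C$ such that
$$\max_i\deg_{\xi_i}f\le\deg_{\mathbf w}f\le C\sum_i\deg_{\xi_i}f\qquad\text{for all }f\ne0.$$
\end{lemma}

\begin{proof}
Extend the derivation $\delta$ by $\delta s_i=0$. Then $\Phi_{\mathbf w}\delta\Phi_{\mathbf w}^{-1}$ kills each $s_i$, so it raises total degree by no more than the largest degree of its values on a finite generating set of $A$. This proves boundedness. The first inequality follows by setting all but one of the $s_i$ equal to zero. For the second, let $\mathbf w'=(\xi_2,\ldots,\xi_l)$, and let $c\ge0$ bound the $\deg_{\mathbf w'}$-degree of $\xi_1$. Then
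$$\deg_{\mathbf w}f=\max_j\bigl(j+\deg_{\mathbf w'}(\xi_1^jf)\bigr)\le\deg_{\mathbf w'}f+(1+c)\deg_{\xi_1}f,$$
and we conclude by induction on $l$.
\end{proof}

\subsection{The effect of a high twist}

\begin{lemma}[Twist lemma]\label{LemmaTwist}
Let $v$ be a degree function on $A$, let $K\ge1$, and let $\partial$ be a flow of $v$-degree $\le K$. Let $r\in\ker\partial$ have degree $\rho=v(r)\ge1$, and let $t=\exp(\pm r^M\partial)$ with $M\ge6K$. For $f\ne0$ and $k=\deg_\partial f$, the following hold:
\begin{enumerate}
\item\label{ItemUpper} $v(tf)\le v(f)+k(M\rho+K)$.
\item\label{ItemLower} $v(f)+v(tf)\ge k(M\rho-K)$.
\item\label{ItemDivisible} If $k\ge1$ and $v(f)\le Mk/8$, then $\overline{tf}$ is divisible by $\bar r^{\,M\lceil k/2\rceil}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $F(s)=\sum_{j=0}^k s^j\partial^jf/j!$ and $z=\pm r^M$, so that $tf=F(z)$. The $j^{\text{th}}$ term of $F(z)$ has degree at most $v(f)+j(M\rho+K)$, which proves (\ref{ItemUpper}).

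For (\ref{ItemLower}), extend the valuation $-v$ to an algebraic closure $\Omega$ of the fraction field of $A$. For $y\in\Omega$ and $H\in\Omega[s]$ put
$$\|H\|_y=\max_j\bigl(v(H^{(j)}(y))-jK\bigr).$$
By Gauss's lemma, $\|\cdot\|_y$ takes products to sums. Since $F^{(j)}(0)=\partial^jf$ and $F^{(j)}(z)=\partial^j(tf)$, we have $\|F\|_0=v(f)$ and $\|F\|_z=v(tf)$. Factor $F=c\prod_{i=1}^k(s-y_i)$. The coefficient $c$ lies in $A$, so $v(c)\ge0$. For each root, one of $v(y_i)$, $v(z-y_i)$ is at least $v(z)=M\rho$, and therefore
$$\|s-y_i\|_0+\|s-y_i\|_z=\max\{v(y_i),-K\}+\max\{v(z-y_i),-K\}\ge M\rho-K.$$
Summing over the roots proves (\ref{ItemLower}).

For (\ref{ItemDivisible}), let $h=\lceil k/2\rceil$ and write $tf=f_0+r^{Mh}f_1$, where $f_0$ is the sum of the terms with $j<h$ and $f_1\in A$. Using $h-1<k/2$, then $M\ge6K$, and then (\ref{ItemLower}), we get
$$v(f_0)<\frac{Mk}8+\frac k2(M\rho+K)\le k(M\rho-K)-\frac{Mk}8\le v(tf).$$
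Hence $\overline{tf}=\bar r^{\,Mh}\bar f_1$.
\end{proof}

\section{The twisting axioms}
\label{SectionAxioms}

For $0\ne r\in A$, let $B(r)$ be the algebraic closure in $A$ of the subalgebra generated by the divisors of $r$. Note that $B(gr)=gB(r)$ for $g\in\Aut(X)$, and that a flow which kills $r$ kills $B(r)$.

Consider flows $\alpha,\beta$, nonzero functions $a\in\ker\alpha$ and $b\in\ker\beta$, and a degree function $v$ on $A$. Let $\Gamma$ be the group generated by the twists $\exp(a^M\alpha)$ and $\exp(b^M\beta)$ for $M\ge2$. Given a group $G$ with $\Gamma\le G\le\Aut(X)$, we call $(\alpha,a,\beta,b,v)$ a \emph{twisting datum for $G$} if the following axioms hold.
\begin{description}
\item[Comparison:] Every flow is $v$-bounded, and there is an integer $C\ge1$ such that $v/C\le\deg_\alpha+\deg_\beta\le Cv$ on $A-\{0\}$.
\item[Whitehead:] There is no flow whose leading part kills both $\bar a$ and $\bar b$.
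\item[Separation:] Let $g\in G$, let $(\xi,r)$ be $(\alpha,a)$ or $(\beta,b)$, and let $r'\in\{a,b\}$. If $g\cdot\xi$ kills $r'$, then $B(gr)=B(r')$.
\item[Rigidity:] For each $r\in\{a,b\}$, the algebra $B(r)$ has a transcendence basis such that $u(u-1)$ divides $r$ for each member $u$. Also, there is a smooth point of $X$ at which $a$ and $b$ vanish and the differentials of $B(a)\cup B(b)$ span the cotangent space.
\end{description}
By the \emph{Whitehead} axiom, no flow kills both $a$ and $b$. Thus $\alpha b\ne0$ and $\beta a\ne0$, and so $v(a),v(b)\ge1$ by \emph{Comparison}.

The following proposition is proved in Sections~\ref{SectionPaths}--\ref{SectionProof}.

\begin{proposition}\label{PropWPD}
If $G$ has a twisting datum, then $G$ acts on a quasi-tree so that some $\phi\in\Gamma$ is a loxodromic WPD element.
\end{proposition}

To apply it we need:

\begin{proposition}\label{PropDatum}
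Any two flows $\alpha,\beta$ with different kernels belong to a twisting datum for $\Aut(X)$.
\end{proposition}

\begin{proof}
Let $v=\deg_{(\alpha,\beta)}$, so \emph{Comparison} holds by Lemma~\ref{LemmaWords}. Let $R\subset\gr_vA$ be the subalgebra spanned by the leading forms of elements of $\ker\alpha$. Its transcendence degree is finite, because functions with algebraically independent leading forms are algebraically independent.

Choose a smooth point $x$ at which the differentials of $\ker\alpha\cup\ker\beta$ span the cotangent space. Choose a finite set $S_\alpha\subset\ker\alpha$ of nonconstant functions, containing a transcendence basis of $\ker\alpha$ that vanishes at $x$, such that $R$ is algebraic over the algebra generated by the leading forms of $S_\alpha$. Choose a transcendence basis $S_\beta$ of $\ker\beta$ that vanishes at $x$. The bases are nonempty, since the existence of two different kernels forces $n\ge2$. Put
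$$a=\prod_{u\in S_\alpha}u(u-1),\qquad b=\prod_{u\in S_\beta}u(u-1).$$
Then $B(a)=\ker\alpha$ and $B(b)=\ker\beta$, and \emph{Rigidity} holds. If $g\cdot\xi$ kills $r'$, then its kernel $B(gr)$ contains the kernel $B(r')$, so the two are equal. This is \emph{Separation}. In the same way $\alpha b\ne0$.

It remains to prove \emph{Whitehead}. Taking the top homogeneous part of $\exp(s_2\beta)\exp(s_1\alpha)f$ embeds $\gr_vA$ in $A[s_1,s_2]$, and it takes $R$ into $A[s_2]$. The polynomial $\exp(s_2\beta)\exp(s_1\alpha)b$ has positive degree and equals $b$ when $s_1=0$, so its top part is divisible by $s_1$. Hence $\bar b$ is transcendental over $R$. It follows that the leading form of every nonzero element of $(\ker\alpha)[b]$ lies in $R[\bar b]$.

Each nonzero $f\in A$ satisfies a nontrivial relation $\sum c_jf^j=0$ with $c_j\in(\ker\alpha)[b]$. The terms of largest degree give a nontrivial relation $\sum_{j\in J}\bar c_j\bar f^j=0$. Thus $\gr_vA$ is algebraic over $R[\bar b]$. If the leading part of a flow killed $\bar a$ and $\bar b$, it would kill $\bar u$ for each $u\in S_\alpha$, hence $R[\bar b]$, and hence all of $\gr_vA$. But leading parts are nonzero.
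\end{proof}

\section{Twist paths}
\label{SectionPaths}

Fix a twisting datum for $G$, and fix transcendence bases of $\ker\alpha$ and $\ker\beta$. Choose an integer $K\ge1$ that bounds the $v$-degrees of $\alpha$, $\beta$, $a$, $b$, and of the members of these bases. Put
$$N=16CK.$$

\subsection{Twist paths and their walls}

Given signs $\epsilon_m=\pm1$ and integers $N_m\ge N$ for $m\in\Z$, define flows $\partial_m$, functions $r_m\in\ker\partial_m$ and degree functions $v_m$ as follows. Start with
$$(\partial_0,r_0)=(\alpha,a),\qquad(\partial_1,r_1)=(\beta,b),\qquad v_0=v,$$
and continue in both directions by the rule
$$t_m=\exp(\epsilon_m r_m^{N_m}\partial_m),\qquad(\partial_{m+1},r_{m+1},v_m)=t_m\cdot(\partial_{m-1},r_{m-1},v_{m-1}).$$
The twist $t_m$ fixes $\partial_m$ and $r_m$. By induction each $t_m$ lies in $\Gamma$, and the data $(\partial_m,r_m)$, $(\partial_{m+1},r_{m+1})$, $v_m$ form a $\Gamma$-translate of the twisting datum, with the even index corresponding to $(\alpha,a)$. So the axioms hold at every step, with the same constants.

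A \emph{twist path} is a $G$-translate of such a sequence. We call the indices $m$ its \emph{walls}, and picture $v_m$ as lying between walls $m$ and $m+1$. Write $d_m=\deg_{\partial_m}$.

\begin{lemma}\label{LemmaConvex}
For each twist path, each $f\ne0$ and each $m$:
\begin{enumerate}
\item\label{ItemStep} Each of $v_{m-1}(f)$, $v_m(f)$ is at most $1+CK(N_m+1)$ times the other.
\item\label{ItemSum} $v_{m-1}(f)+v_m(f)\ge\frac56N_m\,d_m(f)$.
\item\label{ItemConvex} $d_{m-1}(f)+d_{m+1}(f)\ge\frac{N_m}{2C}\,d_m(f)$. In particular $m\mapsto d_m(f)$ is convex.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $v_m(f)=v_{m-1}(t_m^{-1}f)$ and $v_{m-1}(f)=v_m(t_mf)$. So (\ref{ItemStep}) and (\ref{ItemSum}) follow from Lemma~\ref{LemmaTwist} and \emph{Comparison}. Item (\ref{ItemConvex}) follows from (\ref{ItemSum}), because $v_{m-1}+v_m\le C(d_{m-1}+2d_m+d_{m+1})$ and $N_m\ge6C$.
\end{proof}

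\begin{definition}[Sides of a wall]
A function $f$ with $d_m(f)>0$ is \emph{left of $m$} if $v_{m-1}(f)\le Nd_m(f)/8$, and is \emph{right of $m$} if $v_m(f)\le Nd_m(f)/8$. A function killed by $\partial_m$ is on neither side.

A flow is \emph{left of $m$} if its leading part with respect to $v_{m-1}$ does not kill $\bar r_m$, and is \emph{right of $m$} if its leading part with respect to $v_m$ does not kill $\bar r_m$.

The wall $m$ \emph{separates} a function from a flow if one of them is left of $m$ and the other is right of $m$.
\end{definition}

The \emph{Whitehead} axiom for $v_m$ says that every flow is right of $m$ or left of $m+1$. The next lemma applies to every flow on $X$, and it is the reason that we need no generating set for $G$.

\begin{lemma}[Contraction]\label{LemmaContraction}
If the wall $m$ separates the function $f$ from the flow $\delta$, then
$$\deg_\delta f\ge\frac N2\,d_m(f)>d_m(f)>0.$$
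\end{lemma}

\begin{proof}
Suppose that $f$ is left of $m$ and $\delta$ is right of $m$; the other case is symmetric. Put $h=N_m\lceil d_m(f)/2\rceil$. By Lemma~\ref{LemmaTwist}~(\ref{ItemDivisible}), the $v_{m-1}$-leading form of $t_m^{-1}f$ is divisible by $\bar r_m^{\,h}$. The twist $t_m$ fixes $r_m$ and induces an isomorphism $\gr_{v_{m-1}}A\to\gr_{v_m}A$. So the $v_m$-leading form of $f$ is divisible by $\bar r_m^{\,h}$, and Lemma~\ref{LemmaLeading} applies.
\end{proof}

\subsection{Projecting to a twist path}

A function is \emph{invisible} to a twist path if it is killed by $\partial_m$ and $\partial_{m+1}$ for some $m$, and otherwise it is \emph{visible}. An invisible function is fixed by $t_m$ and $t_{m+1}$, so by induction it is killed by every flow of the path. The invisible functions therefore form a subalgebra of transcendence degree $\le n-2$. Hence every transcendence basis of the kernel of a flow has a visible member. Since a complex vector space is not a finite union of proper subspaces, the linear span of that basis contains a function visible to any given finite collection of twist paths.

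\begin{lemma}[Positions]\label{LemmaPositions}
For each twist path one can assign an integer $\pi(f)$ to each visible function $f$, and an integer $\pi(\delta)$ to each flow $\delta$, so that the following hold:
\begin{enumerate}
\item\label{ItemRetract} If $\partial_mf=0$ then $\pi(f)=m$. Also $\pi(\partial_m)=m$.
\item\label{ItemKernel} If $\delta f=0$ then $\abs{\pi(f)-\pi(\delta)}\le2$.
\item\label{ItemBetween} If $m$ lies between $\pi(f)$ and $\pi(\delta)$, at distance $\ge2$ from each, then $m$ separates $f$ from $\delta$.
\item\label{ItemGrowth} If $\abs{\pi(f)-\pi(\delta)}\ge4+i$ with $i\ge0$, then $\deg_\delta f\ge7^iN/2$.
\end{enumerate}
The assignment commutes with translating the path by $G$ and with shifting its indices.
\end{lemma}

\begin{proof}
Let $f$ be visible. For each $m$, the larger of $d_m(f)$, $d_{m+1}(f)$ is positive and at least $v_m(f)/2C$. Since $2C\le N/8$, the function $f$ is right of $m$ or left of $m+1$.

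If $f$ is left of $m$, then $v_m(f)\ge Nd_m(f)/2$ by Lemma~\ref{LemmaConvex}~(\ref{ItemSum}). So $f$ is not right of $m$, hence it is left of $m+1$, and
\begin{equation}\label{EqGrowth}
d_{m+1}(f)\ge v_m(f)/C-d_m(f)\ge7d_m(f).
\end{equation}
Symmetrically, if $f$ is right of $m$, then it is right of $m-1$ and $d_{m-1}(f)\ge7d_m(f)$. Positive integers cannot decrease forever, so $f$ is not left of every wall, and is not right of every wall. There is therefore a unique integer $\pi(f)$ such that $f$ is left of $m$ exactly when $m>\pi(f)$. The function $f$ is right of every $m<\pi(f)$. If $\partial_mf=0$, then $f$ is on neither side of $m$, so $\pi(f)=m$.

Now let $\delta$ be a flow and let $f\in\ker\delta$ be visible. By Lemma~\ref{LemmaContraction}, no wall separates $f$ from $\delta$. Thus $\delta$ is not right of any $m>\pi(f)$, and is not left of any $m<\pi(f)$. By \emph{Whitehead}, $\delta$ is left of every $m\ge\pi(f)+2$ and right of every $m\le\pi(f)-2$. Another visible $f'\in\ker\delta$ cannot be left of $\pi(f)-2$, so $\pi(f')\ge\pi(f)-2$.

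Define $\pi(\delta)$ to be the least value of $\pi$ on the visible elements of $\ker\delta$. Items (\ref{ItemRetract})--(\ref{ItemBetween}) follow. For (\ref{ItemGrowth}), say $\pi(f)<\pi(\delta)$. The wall $m=\pi(f)+2+i$ separates $f$ from $\delta$, and $d_m(f)\ge7^i$ by \eqref{EqGrowth}. Now apply Lemma~\ref{LemmaContraction}.
\end{proof}

\subsection{Comparing two twist paths}

Consider a second twist path, with flows $\delta_j$ and position function $\pi'$.

\begin{lemma}[Coarse Lipschitz]\label{LemmaLipschitz}
For all $j$ we have $\abs{\pi(\delta_j)-\pi(\delta_{j+1})}\le5$.
\end{lemma}

\begin{proof}
The appropriate translate of one of our fixed transcendence bases contains a function $f\in\ker\delta_j$ that is visible to the first path and satisfies $\deg_{\delta_{j+1}}f\le CK<N/2$. By Lemma~\ref{LemmaPositions}, $\pi(f)$ is within $2$ of $\pi(\delta_j)$ and within $3$ of $\pi(\delta_{j+1})$.
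\end{proof}

\begin{lemma}[Two walls]\label{LemmaTwoWalls}
There do not exist $f,m,j$ such that wall $m$ of the first path separates $f$ from $\delta_j$, and wall $j$ of the second path separates $f$ from $\partial_m$.
\end{lemma}

\begin{proof}
By Lemma~\ref{LemmaContraction}, each of $\deg_{\delta_j}f$ and $\deg_{\partial_m}f$ would exceed the other.
\end{proof}

Suppose that $j_-,j_+$ are indices with $x_-=\pi(\delta_{j_-})<x_+=\pi(\delta_{j_+})$. Call an index $j$ \emph{inner} if it lies between $j_-$ and $j_+$, and $x_-+10\le\pi(\delta_j)\le x_+-10$.

\begin{lemma}[Definite progress]\label{LemmaProgress}
If $j,l$ are inner then $\abs{j-l}\le22+5\abs{\pi(\delta_j)-\pi(\delta_l)}$.
\end{lemma}

\begin{proof}
We assume $j_-<j_+$; the other case is the same with the order on the second path reversed. Let $j$ be inner and put $x=\pi(\delta_j)$. By Lemma~\ref{LemmaLipschitz} we have $j_-+2\le j\le j_+-2$.

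Choose $f\in\ker\delta_{j_-}$ visible to both paths. Then $\pi'(f)=j_-$ and $\pi(f)\le x_-+2$. So wall $x-2$ of the first path separates $f$ from $\delta_j$. By Lemma~\ref{LemmaTwoWalls}, wall $j$ of the second path does not separate $f$ from $\partial_{x-2}$, and hence $\pi'(\partial_{x-2})\le j+1$. Lemma~\ref{LemmaLipschitz}, with the paths interchanged, gives $\pi'(\partial_x)\le j+11$. Using $j_+$ in place of $j_-$ gives $\pi'(\partial_x)\ge j-11$.

The same estimate holds for $l$, and one more application of Lemma~\ref{LemmaLipschitz} finishes the proof.
\end{proof}

\section{The axis}
\label{SectionAxis}

Put
$$P=10001,\qquad Q=CK\bigl(1+CK(N+1)\bigr)^P,\qquad N'=4CQ+1.$$
Call an integer \emph{heavy} if it is divisible by $P$, and \emph{light} otherwise. The \emph{axis} is the twist path that starts from the twisting datum and has the following exponents and signs. Take $N_m=N'$ for heavy $m$ and $N_m=N$ for light $m$. Take $\epsilon_m=1$ if $m$ is congruent modulo $2P$ to one of $0,\ldots,P$, and $\epsilon_m=-1$ otherwise. From now on $\partial_m,r_m,t_m,d_m,\pi$ refer to the axis, and $B_m=B(r_m)$.

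The element $t_{m+2}t_{m+1}$ takes the data $(\partial_m,r_m),(\partial_{m+1},r_{m+1}),v_m$ to the data with indices increased by $2$. The exponents and signs have period $2P$, so
$$\phi=t_{2P}\cdots t_2t_1\in\Gamma$$
shifts the entire axis by $2P$. In particular $\pi(\phi\cdot\delta)=\pi(\delta)+2P$, and $\phi$ has infinite order.

The signs were chosen so that the axis is a mirror image of itself around each heavy wall $m$:
\begin{equation}\label{EqMirror}
(\partial_{m+i},r_{m+i})=t_m\cdot(\partial_{m-i},r_{m-i})\qquad\text{for }0\le i\le P.
\end{equation}
This is clear for $i=0,1$. If it holds for $i-1$ and $i$, where $0<i<P$, then $t_{m+i}=t_mt_{m-i}^{-1}t_m^{-1}$, because $\epsilon_{m+i}=-\epsilon_{m-i}$. Applying this element to the equation for $i-1$ gives the equation for $i+1$.

\subsection{Four heavy walls have finite stabilizer}

We use Iitaka's theorem that a variety of log general type has finite automorphism group, in the following form \cite[Chapter~11]{Iitaka}: \emph{a smooth irreducible $n$-dimensional variety that admits a dominant morphism to $(\C-\{0,1\})^n$ has finite automorphism group.}

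\begin{lemma}\label{LemmaFinite}
The subgroup of $\Aut(X)$ that preserves each of $B_{-P},B_0,B_P,B_{2P}$ is finite.
\end{lemma}

\begin{proof}
Let $m$ be heavy. The convex sequence $i\mapsto d_i(r_{m+P})$ vanishes at $m+P$ and is positive at $m+P-1$, so it is positive at $m-P$. Hence $r_{m+P}\notin B_{m-P}$, and so $r_{m+P}$ is transcendental over $B_{m-P}$. Let $U_m$ be the set of smooth points at which the differentials of $B_{m-P}\cup B_{m+P}$ span a space of dimension greater than $\trdeg B_{m-P}$. This set is open and nonempty.

By \eqref{EqMirror} we have $B_{m+P}=t_mB_{m-P}$. For every $f$, the difference $t_mf-f$ is divisible by $r_m^2$. So at a smooth point where $r_m$ vanishes, the differentials of $B_{m+P}$ are the same as those of $B_{m-P}$. Therefore $r_m$ has no zero on $U_m$.

Let $\mathfrak m$ be the maximal ideal of the point given by \emph{Rigidity}. The automorphisms $g$ such that $gf-f\in\mathfrak m^2$ for all $f$ form a group, which contains the generators of $\Gamma$. Since $P$ is odd, $B_P$ is a $\Gamma$-translate of $B(b)$. So the differentials of $B_0\cup B_P$ span the cotangent space at this point, and $B_0\cup B_P$ generates an algebra of transcendence degree $n$. By \emph{Rigidity} there are algebraically independent functions $u_1,\ldots,u_n$ such that each $u_i(u_i-1)$ divides $r_0$ or $r_P$.

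These functions map $U=U_0\cap U_P$ dominantly to $(\C-\{0,1\})^n$. The subgroup in question preserves $U$ and acts faithfully on it, so it is finite.
\end{proof}

\subsection{Matching heavy walls}

\begin{proposition}\label{PropMatching}
Let $g\in G$, put $\delta_j=g\cdot\partial_j$, and suppose that $x_-=\pi(\delta_{j_-})<x_+=\pi(\delta_{j_+})$. For each heavy $m$ with $x_-+1000\le m\le x_+-1000$, there is a heavy inner index $j$ such that $\abs{\pi(\delta_j)-m}\le717$ and $gB_j=B_m$.
\end{proposition}

The idea is that $gr_j$ has moderate degree on both sides of the heavy wall $m$, which is possible only if the twist at that wall fixes it.

\begin{sublemma}\label{SublemmaKills}
In this setting let $c\le717$ be a positive integer, and let $j$ be an index between $j_-$ and $j_+$ with $\abs{\pi(\delta_j)-m}\le c$. If every $i\ne j$ with $\abs{i-j}\le10c+72$ is light, then $\partial_m$ kills $gr_j$.
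\end{sublemma}

Granting the sublemma, we prove the proposition.

\begin{proof}[Proof of Proposition~\ref{PropMatching}]
By Lemma~\ref{LemmaLipschitz} there is an index $j_0$ between $j_-$ and $j_+$ with $\abs{\pi(\delta_{j_0})-m}\le2$, and its distance from each of $j_\pm$ exceeds $143$.

Suppose that every integer within $143$ of $j_0$ is light. Then the sublemma with $c=7$ applies to both $j_0$ and $j_0+1$. So $\partial_m$ kills both $gr_{j_0}$ and $gr_{j_0+1}$, contrary to \emph{Whitehead}.

Hence there is a heavy $j$ with $\abs{j-j_0}\le143$. It satisfies $\abs{\pi(\delta_j)-m}\le717$ and is inner. Since $10\cdot717+72<P$, the sublemma shows that $\partial_m$ kills $gr_j$. By \emph{Separation}, $gB_j=B_m$.
\end{proof}

\begin{proof}[Proof of Sublemma~\ref{SublemmaKills}]
Put $f=gr_j\in\ker\delta_j$. We may assume that $f$ is visible to the axis, and then $\abs{\pi(f)-m}\le c+2$. Put $m_\pm=m\pm(c+4)$.

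By Lemma~\ref{LemmaLipschitz} there is an index $l$ between $j_-$ and $j_+$ with $m_++2\le\pi(\delta_l)\le m_++6$. Both $j$ and $l$ are inner, so Lemma~\ref{LemmaProgress} gives
$$\abs{l-j}\le22+5(2c+10)=10c+72<P.$$
All walls strictly between $j$ and $l$ are therefore light. The function $f$ has degree $\le K$ for both $g\cdot v_{j-1}$ and $g\cdot v_j$. Applying Lemma~\ref{LemmaConvex}~(\ref{ItemStep}) across these light walls of the translated axis, and then \emph{Comparison}, we get $\deg_{\delta_l}f\le Q$.

The wall $m_+$ separates $f$ from $\delta_l$, so $d_{m_+}(f)\le Q$ by Lemma~\ref{LemmaContraction}. In the same way $d_{m_-}(f)\le Q$. By convexity $d_{m\pm1}(f)\le Q$. Since $m$ is heavy, Lemma~\ref{LemmaConvex}~(\ref{ItemConvex}) gives $N'd_m(f)\le4CQ<N'$, and so $d_m(f)=0$.
\end{proof}

\subsection{Translates of the axis}

For $g\in G$ put
$$D(g)=\diam\{\pi(g\cdot\partial_j)\mid j\in\Z\}.$$
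This depends only on the double coset $\cyc g\cyc$. Let $E\le G$ be the subgroup consisting of all $g$ such that $g\phi^kg^{-1}=\phi^{k'}$ for some nonzero integers $k,k'$.

\begin{proposition}\label{PropBounded}
The group $\cyc$ has finite index in $E$, and $D$ is bounded on $G-E$.
\end{proposition}

\begin{proof}
Suppose that $D(g)\ge5P+2000$. Then, for suitable $j_\pm$, Proposition~\ref{PropMatching} applies to four walls $m-P,m,m+P,m+2P$, where $m=2Pi$ for some integer $i$. By Lemma~\ref{LemmaProgress}, the four matching indices differ by at most $22+5(3P+1434)$. So for some $l$ the element $g'=\phi^{-i}g\phi^l$ satisfies
$$g'(B_{j_1},B_{j_2},B_{j_3},B_{j_4})=(B_{-P},B_0,B_P,B_{2P}),$$
where $(j_1,\ldots,j_4)$ belongs to a finite set independent of $g$. By Lemma~\ref{LemmaFinite}, $g'$ belongs to a finite set $S\subset G$ independent of $g$. Thus $D\ge5P+2000$ on only finitely many double cosets.

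If $D(g)=\infty$, the argument applies for infinitely many $i$. Two of them give the same element of $S$, and it follows that $g\in E$. Hence $D$ is bounded on $G-E$.

Conversely, if $g\phi^kg^{-1}=\phi^{k'}$ with $k,k'\ne0$, then $\pi(g\phi^{ki}\cdot\partial_0)=\pi(g\cdot\partial_0)+2Pk'i$, and so $D(g)=\infty$. Thus $E$ is a finite union of double cosets. Each of these is a finite union of cosets, because $E$ commensurates $\cyc$.
\end{proof}

The group $E$ is infinite and virtually cyclic, so it acts properly by isometries on $\R$. We normalize the action so that $\phi(x)=x+2P$. An element of $E$ need not preserve the axis, but it nearly preserves positions.

\begin{lemma}\label{LemmaParallel}
The quantity $\abs{e(\pi(e^{-1}\cdot\delta))-\pi(\delta)}$ is bounded, uniformly over $e\in E$ and all flows $\delta$.
\end{lemma}

\begin{proof}
The quantity depends only on $\delta$ and the coset $e\cyc$, so we may fix $e$. The translate of the axis by $e$ has flows $\delta_j=e\cdot\partial_j$ and position function $\pi'=\pi\circ e^{-1}$. Since $e$ conjugates some nontrivial power $\phi^k$ to $\phi^{\pm k}$, the sequences $\pi(\delta_j)-e(j)$ and $e(\pi'(\partial_m))-m$ are periodic. Let $c$ bound their absolute values.

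Choose $f\in\ker\delta$ visible to both paths, and put $x=\pi(f)$ and $y=e(\pi'(f))$. Suppose that $\abs{x-y}\ge c+6$. Let $m$ be the integer at distance $2$ from $x$ in the direction of $y$. Let $j$ be the integer such that $e(j)$ is at distance $2$ from $y$ in the direction of $x$. By Lemma~\ref{LemmaPositions}~(\ref{ItemBetween}), $m$ separates $f$ from $\delta_j$, and $j$ separates $f$ from $\partial_m$. This contradicts Lemma~\ref{LemmaTwoWalls}. So $\abs{x-y}<c+6$, and Lemma~\ref{LemmaPositions}~(\ref{ItemKernel}) gives the bound $c+10$.
\end{proof}

\section{Proof of the Main Theorem}
\label{SectionProof}

\subsection{The projection axioms}

Let $\bY$ be a collection of lines, each isometric to $\R$. Suppose that for distinct $Y,Z\in\bY$ we are given a nonempty subset $\pi_Y(Z)\subset Y$, and write $d_Y(Z,W)=\diam(\pi_Y(Z)\cup\pi_Y(W))$. Consider the following axioms, for a constant $\theta$.
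\begin{description}
\item[(P0)] $\diam\pi_Y(Z)\le\theta$.
\item[(P1)] For distinct $Y,Z,W$, at most one of $d_Y(Z,W)$, $d_Z(Y,W)$, $d_W(Y,Z)$ exceeds $\theta$.
\item[(P2)] For all $Z,W$, only finitely many $Y\ne Z,W$ satisfy $d_Y(Z,W)>\theta$.
\end{description}

\begin{theorem}[\cite{BBF}, Theorems A and B]\label{TheoremBBF}
If these axioms hold, then there is a quasi-tree containing disjoint isometric copies of the lines of $\bY$, in which the nearest point projection of $Z$ to $Y\ne Z$ is uniformly bounded and uniformly close to $\pi_Y(Z)$. A group that permutes the lines isometrically and respects the projections acts isometrically on this quasi-tree.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{PropWPD}]
The space $G\times_E\R$ is a disjoint union of lines, one for each coset in $G/E$. Let $\bY$ be this collection of lines. Each element $g$ of the coset of $Y$ gives a coordinate $x\mapsto[g,x]$ on $Y$. It also gives a twist path, the $g$-translate of the axis, whose position function we regard as taking values in $Y$:
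$$\pi_g(\delta)=[g,\pi(g^{-1}\cdot\delta)].$$
The \emph{flows of $Y$} are the flows $g\cdot\partial_j$, for all $j$ and all $g$ in its coset. Define $\pi_Y(Z)$ to be the set of all $\pi_g(\delta)$, where $g$ is in the coset of $Y$ and $\delta$ is a flow of $Z$. These projections are $G$-equivariant.

\subparagraph{Axiom (P0).} By Lemma~\ref{LemmaParallel} we may fix one $g$ in the coset of $Y$. Let $hE$ be the coset of $Z$. The flows of $Z$ are the flows $he\cdot\partial_j$, where $e$ runs over a fixed finite set of representatives of $E/\cyc$. For each $e$, their positions form a set of diameter $D(g^{-1}he)$, which is uniformly bounded by Proposition~\ref{PropBounded}.

To compare these sets, choose $u$ in our fixed transcendence basis of $\ker\alpha$ such that $hu$ is visible to the $g$-translate of the axis. The number $\deg_{he\cdot\partial_0}(hu)=\deg_{e\cdot\partial_0}u$ belongs to a fixed finite set. By Lemma~\ref{LemmaPositions}~(\ref{ItemGrowth}), each point $\pi_g(he\cdot\partial_0)$ is uniformly close to $\pi_g(hu)$. This proves (P0).

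\smallskip

Now choose one representative of each coset, so that each line has a coordinate, walls and positions. By (P0) and Lemma~\ref{LemmaPositions}~(\ref{ItemKernel}), there is a constant $\theta_0$ with the following property. For $Y\ne Z$, the set $\pi_Y(Z)$, together with the positions on $Y$ of all visible functions killed by a flow of $Z$, has diameter $\le\theta_0$. Put
$$\theta_1=2\theta_0+5,\qquad\theta=2\theta_1+2\theta_0+5.$$

\subparagraph{Axiom (P1).} We prove this with the smaller constant $\theta_1$. Suppose that $d_Y(Z,W)>\theta_1$ and $d_Z(Y,W)>\theta_1$. Choose a function $f$ that is killed by a flow of $W$ and is visible to both $Y$ and $Z$. Choose points of $\pi_Y(W)$ and $\pi_Y(Z)$ more than $\theta_1$ apart, and let $m$ be a wall of $Y$ nearest their midpoint. By Lemma~\ref{LemmaPositions}~(\ref{ItemBetween}), $m$ separates $f$ from every flow of $Z$. In the same way some wall of $Z$ separates $f$ from every flow of $Y$. This contradicts Lemma~\ref{LemmaTwoWalls}.

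\subparagraph{Axiom (P2).} Fix a flow $\delta$ of $Z$. Let $V$ be the linear span of a transcendence basis of the kernel of a flow of $W$, and let $T$ be the maximum of $\deg_\delta$ on $V$. Given distinct lines $Y_1,\ldots,Y_k$ with $d_{Y_i}(Z,W)>\theta$, we show that $k\le T$.

Choose $f\in V$ visible to every $Y_i$. Choose points of $\pi_{Y_i}(W)$ and $\pi_{Y_i}(Z)$ more than $\theta$ apart. Let $m_i$ be a wall of $Y_i$ nearest their midpoint, and let $\eta_i$ be the flow at that wall. Then $m_i$ separates $f$ from $\delta$, so $1\le\deg_{\eta_i}f\le T$ by Lemma~\ref{LemmaContraction}.

Given $i\ne l$, by (P1) we may assume that $d_{Y_i}(Y_l,Z)\le\theta_1$. Then $m_i$ also separates $f$ from $\eta_l$, so $\deg_{\eta_l}f>\deg_{\eta_i}f$. The integers $\deg_{\eta_i}f$ are therefore distinct, and $k\le T$.

\subparagraph{The WPD element.} By Theorem~\ref{TheoremBBF}, $G$ acts on a quasi-tree. The element $\phi$ translates the line $Y$ of the coset $E$ by $2P$, so it is loxodromic. It suffices to check the WPD condition at a point $x\in Y$. If $g$ moves $x$ and $\phi^Mx$ by at most $R$, then the nearest point projection of $gY$ to $Y$ has diameter at least $2PM-4R$. For $M$ large in terms of $R$, this forces $gY=Y$, that is, $g\in E$. Since $E$ acts properly on $Y$, there are finitely many such $g$.
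\end{proof}

\begin{proof}[Proof of the Main Theorem]
Propositions~\ref{PropDatum} and~\ref{PropWPD} give the action and the element $\phi$. A subgroup containing the twists about $\alpha$ and $\beta$ contains $\phi$, which remains WPD for the restricted action. It also contains a copy of $(\C,+)$, so it is not virtually cyclic. By Osin's theorem it is acylindrically hyperbolic. If $X$ does not have two flows with different kernels, then all of its flows commute and $\SAut(X)$ is abelian.
\end{proof}

\subsection{Symplectomorphisms and the Weyl algebra}

Let $A=\C[q_1,\ldots,q_k,p_1,\ldots,p_k]$, with the standard Poisson bracket normalized by $\{p_i,q_i\}=1$.

\begin{proposition}\label{PropSymplectic}
The group $\Symp(\C^{2k})$ has a twisting datum for which $\Gamma$ is generated by transvections $p\mapsto p+\nabla S(q)$ and $q\mapsto q+\nabla S(p)$ with rational coefficients.
\end{proposition}

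\begin{proof}
Consider the polynomials
$$a_0=q_1+\sum_{i=2}^kq_1^{2i-3}q_i,\qquad b_0=p_1+\frac12\sum_{i=2}^kp_i^2.$$
Choose $a\in\Q[q]$ divisible by $\prod_i(q_i-1)(q_i-2)$ and having the same $2k$-jet at the origin as $a_0$. This is possible because the product does not vanish at the origin. Choose $b\in\Q[p]$ in the same way from $b_0$. Let $\alpha=\{a,\cdot\}$ and $\beta=\{b,\cdot\}$, and let $v$ be the total degree. The derivation $a^M\alpha$ has Hamiltonian $a^{M+1}/(M+1)$, and similarly for $b^M\beta$. So the generators of $\Gamma$ are transvections as required.

We have $B(a)=\C[q]$ and $B(b)=\C[p]$. \emph{Rigidity} holds, using the functions $q_i-1$, $p_i-1$ and the point $(1,\ldots,1)$. \emph{Whitehead} holds because every variable divides $\bar a\bar b$. For \emph{Separation}, suppose that $g\cdot\xi=\{gr,\cdot\}$ kills $a$; the case of $b$ is similar. Then $gr$ Poisson commutes with every $q_i$, so $gr\in\C[q]$ and $B(gr)\subset\C[q]$. Both algebras are algebraically closed in $A$ and have transcendence degree $k$, so they are equal.

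For \emph{Comparison}, all derivations are $v$-bounded and $\deg_\alpha,\deg_\beta\le v$. It remains to bound $v$ from above.

We first show that the iterated brackets of $\alpha$ and $\beta$ span the tangent space at the origin. It suffices to show that the differentials of the Hamiltonians $b$ and $\beta^ja$, $0\le j\le2k-2$, span the cotangent space there. These differentials depend only on the $2k$-jets of $a$ and $b$, so we may compute with $a_0$, $b_0$ and $\beta_0=\{b_0,\cdot\}$. We have
$$\exp(s\beta_0)a_0=q_1+s+\sum_{i=2}^k(q_1+s)^{2i-3}(q_i+sp_i),$$
whose linear part in $(q,p)$ is $q_1+\sum_{i\ge2}(s^{2i-3}q_i+s^{2i-2}p_i)$. The coefficients of the powers of $s$ give every coordinate except $p_1$, which is the linear part of $b_0$.

For a sequence $\mathbf w$ of length $l$ in $\alpha,\beta$, evaluating $\Phi_{\mathbf w}$ at the origin gives a polynomial map $\Psi\colon\C^l\to\C^{2k}$. Choose $\mathbf w$ so that the closure of the image of $\Psi$ has maximal dimension. This closure is an irreducible variety through the origin. By maximality it is invariant under both flows, so all of their brackets are tangent to it. The brackets span near the origin, and hence $\Psi$ is dominant.

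Use $\Psi$ to regard $\C(q,p)$ as a subfield of $\C(s_1,\ldots,s_l)$, and extend the valuation $-v$ to a real valuation of the larger field. With $c=\max\{0,v(s_1),\ldots,v(s_l)\}$ we get
$$v(f)\le c\deg(f\circ\Psi)\le c\deg_{\mathbf w}f.$$
Lemma~\ref{LemmaWords} completes the proof of \emph{Comparison}.
\end{proof}

\begin{proof}[Proof of the Symplectic Theorem]
By Propositions~\ref{PropSymplectic} and~\ref{PropWPD} and Osin's theorem, every subgroup of $\Symp(\C^{2k})$ that contains the rational transvections is acylindrically hyperbolic. It remains to realize the automorphism group of the Weyl algebra as such a subgroup.

We use the following results of Belov-Kanel and Kontsevich \cite[Sections~5--7]{BK}. Over a field of odd characteristic $\ell$, the center of the Weyl algebra is the polynomial ring on the $\ell^{\text{th}}$ powers of the $2k$ generators. Restriction of automorphisms to the center is an injective homomorphism that does not raise degrees. It takes a transvection with coefficients in $\mathbf F_\ell$ to the transvection given by the same formula. Finally, the restriction is symplectic whenever the automorphism is a specialization of one defined over a ring flat over $\Z$.

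Identify $\C$ with a nonprincipal ultraproduct of the fields $\overline{\mathbf F}_\ell$. An automorphism of the complex Weyl algebra is defined, along with its inverse, over a finitely generated subring $R\subset\C$. The inclusion of $R$ is induced by homomorphisms $R\to\overline{\mathbf F}_\ell$ for almost all $\ell$. Specializing and restricting to centers gives symplectomorphisms of bounded degree, whose ultraproduct lies in $\Symp(\C^{2k})$. By the results just quoted, this defines an injective homomorphism whose image contains the rational transvections.
\end{proof}

\begin{proof}[Proof of the Corollary]
An acylindrically hyperbolic group has a nonabelian free normal subgroup, and every countable group embeds in one of its quotients \cite{DGO,Osin}. In our case the free subgroup is proper, because $G$ contains $(\C,+)$.

Fix a nonelementary acylindrical action of $G$ on a hyperbolic graph. The counting construction of Bestvina and Fujiwara \cite{BF} gives an infinite dimensional space of homogeneous quasimorphisms, all of which vanish on elements with bounded orbits. Suppose now that $G=\SAut(X)$. Every element is loxodromic or has bounded orbits, and the centralizer of a loxodromic element is virtually cyclic \cite{DGO,Osin}. A twist commutes with a copy of $(\C,+)$, so it has bounded orbits. A nonzero quasimorphism from our space is thus unbounded on $G$, but bounded on the products of any fixed number of twists.
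\end{proof}

\section*{Glossary}

\begin{description}
\item[Axis.] The periodic twist path of Section~\ref{SectionAxis}. Every $P^{\text{th}}$ wall is \emph{heavy}, with exponent $N'$, and the others are \emph{light}, with exponent $N$.
\item[Flow.] A nonzero locally nilpotent derivation of the coordinate ring.
\item[Position.] The integer that records where a flow, or a visible function, projects to a twist path.
\item[Twist.] An automorphism $\exp(r\delta)$, where $\delta$ is a flow and $\delta r=0$.
\item[Twist path.] A bi-infinite sequence of flows in which a high twist about each term carries its predecessor to its successor. Its indices are called \emph{walls}.
\item[Visible function.] A function that is not killed by all the flows of a given twist path.
\end{description}

\end{document}
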